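# Wave maps into the sphere have no stable continuation beyond blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flow of smooth wave maps from two space dimensions into $S^2$ cannot be extended continuously past blow-up. We construct two sequences of smooth solutions whose initial data converge in $C^\infty$ to the same datum and whose limits differ after the blow-up time. Both limits conserve the energy and the degree. Consequently, no selection of weak solutions depends continuously on the data, and no reliable a posteriori error estimator that is stable in the data converges in general beyond blow-up.

**Key words.** wave maps, blow-up, non-uniqueness, weak-strong stability, a posteriori error estimates

**AMS subject classifications.** 35L71, 35B44, 35B30, 65M15

## 1. Introduction

We study wave maps from two space dimensions into the sphere after their gradient has blown up. Smooth solutions can concentrate a harmonic map, a *bubble*, in finite time [10, 15, 17]. Weak solutions exist for all times [18], and numerical schemes converge to weak solutions along subsequences [1, 9]. The question is whether one of these weak solutions is determined by the data in a stable way.

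This question has been raised in both numerics and analysis. Giesselmann, Mäder-Baumdicker and Stonner [5] derived a posteriori error estimates that are effective up to the blow-up time. They observed that an estimator converging at later times would have to single out one weak solution, and left open how this could be done. Jendrej, Lawrie and Rodriguez [7] proposed a candidate: reattach the bubble so that energy and degree are preserved. For a class of radiation fields with power-type behaviour, they conjectured that this continuation is unique.

We show that no stable choice exists in general, even for $C^\infty$ co-rotational data perturbed in the $C^\infty$ topology. For our datum, a bubble collapses at time $0$ and can re-emerge in two ways, with scales
$$e^{-1/t}\qquad\text{and}\qquad O(t^3e^{-1/t}).$$
Both continuations conserve energy and degree, and both are limits of smooth solutions. By weak-strong uniqueness, every continuous selection would have to equal both.

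The mechanism is the following. To leading order, the scale $\lambda(t)$ of a bubble responds to incoming radiation through the equation
$$\ddot\lambda\log\frac1\lambda-\frac{\dot\lambda^2}{2\lambda}=f(t);\tag{1.1}$$
compare [13, 7]. If $f$ oscillates rapidly, the nonlinearity averages to an inward force, as for Kapitza's pendulum [11, §30]. This force is strong for small bubbles and weak for large ones. We choose a smooth $f$ whose outward mean is balanced by the inward force for one bubble, while a larger bubble escapes. Both bubbles can start from size zero.

Two ingredients make this rigorous. First, we obtain exact solutions with prescribed scale by using the radius as the evolution variable, a device familiar from boundary control [12]. Second, we prove a relative energy estimate around an expanding bubble that remains effective as its scale tends to zero. It combines the Bogomol'nyi factorization, as used in [17], with a virial correction in the spirit of [16, 6].

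Section 2 recalls earlier work and the three known facts that we use. Section 3 states the main theorem. Section 4 constructs the smaller bubble exactly and the larger one approximately. Section 5 proves the stability estimate. Section 6 completes the proof and draws the consequences for error estimators. The proofs of four technical lemmas are given in the appendix.

## 2. Background on wave maps

Non-uniqueness of weak wave maps in $3+1$ dimensions goes back to [20]; see also [23]. In the critical dimension $2+1$, the solution map is not uniformly continuous in the energy norm [4]. The solutions of [7] may be continued either with or without the bubble, so an energy inequality alone does not give uniqueness. These two continuations are, however, distinguished by energy conservation. Reverse bubbling for the harmonic map heat flow was found in [2, 22].

Smooth blow-up at the scale $e^{-1/|t|}$ was recently constructed by Colbrook [3], by a different method and for many targets. In higher equivariance classes, blow-up with smooth radiation is impossible [8]. The closest analogue of our result known to us is Merle's theorem [14] for the mass-critical Schrödinger equation, where the phase of the explicit blow-up solution is lost at the singularity. Our two continuations are not related by a symmetry.

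We use the following facts.

**(F1)** If a smooth solution exists on a time interval, then every weak solution with the same data that satisfies the energy inequality coincides with it. See [21] for $\mathbb R^2$ and [5, Section 4] for bounded domains.

**(F2)** Weak limits of sphere-valued wave maps with bounded energy are weak wave maps [18].

**(F3)** The co-rotational equation (3.2) below is locally well-posed in the energy class. Its solutions conserve energy, preserve smoothness and have finite speed of propagation. There is $E_*>0$ such that solutions with energy below $E_*$ and $\psi(t,0)=0$ are global, with $\psi/r$ uniformly bounded in $L^3_tL^6_x(\mathbb R\times\mathbb R^4)$. In particular, a smooth solution continues as long as the energy in some fixed disc around the origin stays below $E_*$. See [20], [19, Chapter 8] and the summary in [8, Section 2.1].

## 3. Problem statement and notation

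Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain containing $0$. We consider maps $u:[-T,T]\times\Omega\to S^2$ solving
$$\partial_t^2u-\Delta u=(|\nabla u|^2-|\partial_tu|^2)u\tag{3.1}$$
with homogeneous Neumann conditions and with data prescribed at $t=-T$. The energy is $E=\frac12\int_\Omega|\partial_tu|^2+|\nabla u|^2\,dx$. As in [5], a *finite energy weak solution* satisfies this problem weakly, and its energy does not exceed the initial energy for almost all times.

A map is *co-rotational* if $u=(\sin\psi\cos\varphi,\sin\psi\sin\varphi,\cos\psi)$ in polar coordinates $(r,\varphi)$, with $\psi=\psi(t,r)$. Then (3.1) becomes
$$\psi_{tt}=\psi_{rr}+\frac{\psi_r}{r}-\frac{\sin\psi\cos\psi}{r^2}.\tag{3.2}$$
We call $\psi$ smooth if $u$ is smooth. The bubbles are the static solutions $Q_\lambda=2\arctan(r/\lambda)$, of energy $4\pi$. We put $Q_0=\pi$.

**Theorem 3.1.** *There are $T>0$, a smooth datum $d_*$, and two sequences $u_n^A,u_n^B$ of smooth co-rotational wave maps on $[-T,T]\times\Omega$, all equal to the south pole outside one compact subset of $\Omega$, with the following properties.*

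*(a) The data of both sequences at $t=-T$ converge to $d_*$ in $C^\infty$.*

*(b) The sequences converge, strongly in the energy norm at every $t\ne0$, to finite energy weak solutions $u^A,u^B$ with datum $d_*$. For all $t\neq0$, both limits have the energy and the degree of $d_*$. They are smooth and equal outside the cone $\{|x|\le t\}$.*

*(c) $u^A(t)\ne u^B(t)$ for every $t\in(0,T]$. More precisely, as $t\searrow0$,*
$$\sup_{r\le t}|\psi^A-Q_{e^{-1/t}}|+\sup_{r\le t}|\psi^B-Q_{\lambda_B(t)}|\to0,\qquad 0<\lambda_B(t)\le Ct^3e^{-1/t}.$$

**Remark 3.2 (Other settings).** The same maps work on $\Omega=\mathbb R^2$. They also work on $\Omega\times(0,1)^j$, and for every closed target containing a totally geodesic round two-sphere.

**Remark 3.3 (Radiation).** Reversing time in $u^A$ and $u^B$ gives two one-bubble blow-up solutions with the same $C^\infty$ radiation and inequivalent blow-up rates. Hence the radiative uniqueness conjectured in [7] does not extend to all smooth radiation fields. The conjecture as stated there concerns power-type radiation and is not contradicted, since ours vanishes to infinite order at the origin.

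**Remark 3.4 (Scope).** The datum $d_*$ is specially constructed, and we make no claim about the stable blow-up regime of [15]. We show that $u^B$ is smooth outside a single point. Inside the cone we only show that $u^A$ is an energy class solution for $t>0$.

For a function $U(t,r)$ we write $\Psi[U]=2\operatorname{arccot}(U/r)\in(0,2\pi)$, so that $\Psi[\lambda]=Q_\lambda$ for constants. With $\Psi=\Psi[U]$ and $w=(1-\cos\Psi)/r$ we have
$$\cos\Psi=\frac{U^2-r^2}{U^2+r^2},\quad \frac{\sin\Psi}r=\frac{2U}{U^2+r^2},\quad \Psi_t=-wU_t,\quad \Psi_r-\frac{\sin\Psi}r=-wU_r.\tag{3.3}$$
The function $\Psi[U]$ solves (3.2) if and only if $\mathcal R[U]=0$, where
$$\mathcal R[U]:=U_{tt}-U_{rr}-(1+2\cos\Psi)\frac{U_r}{r}-\frac{\sin\Psi}{r}(U_t^2-U_r^2).\tag{3.4}$$

Throughout, $\mu=e^{-1/t}$ and $\partial=(\partial_t,\partial_r)$. The function $\chi$ is a fixed smooth cutoff, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

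The construction has two parameters $a$ and $\varepsilon$. We first fix $a$ small, then $T$ small, and finally let $\varepsilon\to0$. The letter $C_0$ denotes absolute constants, which are in particular **independent of $a$**. All other constants, including the exponents in $t^{-C}$, may depend on $a$ and on orders of differentiation, but not on $\varepsilon$. The symbol $o(\cdot)$ refers to $t\searrow0$, uniformly in $\varepsilon$.

## 4. Solutions with prescribed scale

### 4.1. Solutions near the axis

**Lemma 4.1.** *Let $\lambda$ be smooth for small $t>0$, with $t^4\mu\le\lambda\le2$ and $|\lambda^{(j)}|\le C_jt^{-4j}\mu$ for $j\ge1$. For small $t$, the equation $\mathcal R[\Lambda]=0$ has a smooth solution $\Lambda=\Lambda[\lambda]$ on $\{0\le r\le t^{12}\}$, even in $r$, with $\Lambda(t,0)=\lambda(t)$. It satisfies $\Lambda=\lambda(1+O(t^3))$ and*
$$|\partial_t^j(\Lambda-\lambda)|+r|\partial_t^j\Lambda_r|+r^2|\partial_t^j\Lambda_{rr}|\lesssim t^{-C}\mu r^2\qquad(j\ge0),\tag{4.1}$$
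$$\frac{\Lambda_r}{r}=\ddot\lambda\,J\Big(\frac r\lambda\Big)-\frac{\dot\lambda^2}{2\lambda}+O(t^{-C}\mu r^2),\tag{4.2}$$
*where*
$$J(y)=\frac{(1+y^2)^2}{2y^4}\Big(\log(1+y^2)-\frac{y^2}{1+y^2}\Big).$$
*On compact intervals of positive times, all derivatives of $\Lambda$ are bounded in terms of the $C_j$.*

Note that $|J(y)|\le C_0\log(2+y)$, and that $J(y)=\log y-\frac12+O(1/y)$ for $y\geq1$. Thus, for $r\gg\lambda$, (4.2) reads $\Lambda_r/r\approx f[\lambda]+\ddot\lambda(\log r-\frac12)$, where $f[\lambda]$ denotes the left-hand side of (1.1).

### 4.2. Two scales with the same force

For $a\in(0,1)$, let $h(z)=(a^2+\sin^2z)^{1/2}$, and let $\langle\cdot\rangle$ denote the mean over a period. By monotone convergence,
$$m:=\Big\langle\frac{h'^2}{2h}\Big\rangle\to\infty\quad\text{as }a\to0.$$
We assume $m\ge1$. Since $h(h''+h)=a^2+\cos^2z-h'^2\ge0$, we have $h''\ge-\sqrt2$. As $h''$ has mean zero,
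$$\langle|h''|\rangle\le3.\tag{4.3}$$
Integration by parts gives $\langle-h''\log h\rangle=2m$. Hence there is a smooth periodic function $k$ with
$$k''=-h''\log h-\frac{h'^2}{2h}-m .$$

From now on, $h$, $k$ and their derivatives are evaluated at $z=t^{-3}$. For $0<\varepsilon\le\frac12$ we set
$$\sigma=\frac{t^3\mu}{9m},\qquad \ell=\mu+\varepsilon,\qquad D=\log\frac\ell\sigma,\qquad \nu=t\sigma(Dh+k),$$
$$\lambda_B=\sigma h,\qquad \lambda_A=\ell+\lambda_B+\nu .$$
For small $t$ we have $\log(1/t)\le D\le2/t$. The functions $\lambda_B$, $\lambda_B+\varepsilon$ and $\lambda_A$ satisfy the hypotheses of Lemma 4.1, uniformly in $\varepsilon$.

**Lemma 4.2.** *We have*
$$\lambda_A=\ell(1+O(t^3)),\qquad \dot\lambda_A=\dot\mu+O(\mu/t),\qquad |\ddot\lambda_A|\le \frac{3|h''|}{m}t^{-5}\mu+Ct^{-4}\mu,$$
$$|\ddot\mu|+|\ddot\nu|\lesssim t^{-4}D\mu,\qquad |f[\lambda_A]-f[\lambda_B]|\lesssim t^{-4}D^2\mu.$$

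*Proof.* Since $\sigma\dot z^2=t^{-5}\mu/m$, differentiation gives
$$\ddot\lambda_B=\frac{\mu}{mt^5}h''+O(t^{-3}\mu),\qquad \frac{\dot\lambda_B^2}{2\lambda_B}=\frac{\mu}{mt^5}\frac{h'^2}{2h}+O(t^{-3}\mu),$$
$$\ddot\nu=\frac{\mu}{mt^4}(Dh''+k'')+O(t^{-2}D\mu),\qquad \ddot\mu=t^{-4}\mu+O(t^{-3}\mu).$$
Also $|\lambda_B|+|\nu|\lesssim t^3\mu$ and $|\dot\lambda_B|+|\dot\nu|\lesssim\mu/t$. This proves the first four claims.

Using $\log(1/\lambda_B)=\log(1/\ell)+D-\log h$, we find
$$f[\lambda_B]=\ddot\lambda_B\log\frac1\ell+\frac{\mu}{mt^5}(Dh''+k''+m)+O(t^{-3}D\mu),$$
$$f[\lambda_A]=(\ddot\lambda_B+\ddot\mu+\ddot\nu)\log\frac1\ell+O(t^{-4}\mu).$$
Finally, $\log(1/\ell)=1/t+O(D)$, and
$$\frac{\ddot\mu+\ddot\nu}t=\frac{\mu}{mt^5}(Dh''+k''+m)+O(t^{-4}\mu).$$
Subtracting gives the last claim. $\square$

### 4.3. Extension and gluing

**Lemma 4.3.** *For $0\le\varepsilon\le\frac12$, the function $\Psi[\Lambda[\lambda_B+\varepsilon]]$ extends to a smooth solution $\psi_\varepsilon$ of (3.2) on $\{0\le r\le t,\ 0<t\le4T\}$. For all $\alpha$ and $N$,*
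$$|\partial^\alpha(\psi_\varepsilon-Q_\varepsilon)|\le C_{\alpha,N}\,r^N\mu^{1/3}\qquad\text{for }t^{12}\le r\le t.\tag{4.4}$$
*As $\varepsilon\to0$, we have $\psi_\varepsilon\to\psi_0$ in $C^\infty$ on compact subsets of this set.*

We write $\Lambda_B=r\cot(\psi_0/2)$. This function solves $\mathcal R[\Lambda_B]=0$ in the whole cone, and its derivatives of order at most two are $O(t^{-C}\mu^{1/3})$.

We call a family of smooth functions *uniformly flat* if each derivative is $O(r^N)$ for every $N$, uniformly in the family.

**Lemma 4.4.** *Let $0\le\varepsilon\le\frac12$, and let $\phi^\pm$ belong to a uniformly flat family on $[0,4T]$. Then (3.2) has a unique solution $Q_\varepsilon+v$ on $\{|t|\le r\le8T-|t|\}$ with $v$ flat and $v(\pm r,r)=\phi^\pm(r)$. The functions $v$ are uniformly flat. They depend continuously in $C^\infty$ on $(\varepsilon,\phi^+,\phi^-)$.*

### 4.4. An approximate solution and its residual

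Define $t_\varepsilon$ by $\mu(t_\varepsilon)=\varepsilon^8$. Then
$$\ell\le2\mu^{1/8}\ \text{ for }t\ge t_\varepsilon,\qquad \mu\le\varepsilon^4\ \text{ for }t\le2t_\varepsilon .\tag{4.5}$$
Let $R=t^K$. Here $K\ge13$ is so large that $t^{-C}R\le1$ for the exponents $C$ in (4.2) and in (4.1) with $j\le2$. Put
$$Z=\Lambda[\lambda_A]-\Lambda_B-\ell-\nu,$$
$$U^\sharp=\Lambda_B+\varepsilon+\mu\,\chi(r/t^2)+\nu\,\chi(r/t^4)+\chi(r/R)\,Z,$$
$$U=\varepsilon+\theta\,(U^\sharp-\varepsilon),\qquad \theta=1-\chi(t/t_\varepsilon).$$
Thus $U=\varepsilon$ for $t\le t_\varepsilon$, and $U^\sharp=\Lambda[\lambda_A]$ for $r\le R$. On the boundary $r=t$ of the cone, $U=\varepsilon+\theta\Lambda_B$. So $U$ describes the larger bubble, but has almost the boundary values of the smaller one.

We call a quantity *negligible* if it is $O(t^{-C}\ell\mu^{1/16})$.

**Lemma 4.5.** *Let $t_\varepsilon\le t\le T$. For $r\le R$,*
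$$U=\ell(1+O(t)),\qquad U_t=\dot\mu+O(\ell/t),\qquad |U_{rt}|\lesssim t^{-C}\ell r,\tag{4.6}$$
$$|U_r|\le r\log\Big(2+\frac r\ell\Big)\Big(\frac{C_0|h''|}{m}t^{-5}+Ct^{-4}\Big)\mu.\tag{4.7}$$
*For $R\le r\le t$ we have $|U|+|\partial U|\lesssim t^{-C}\mu^{1/8}$. For all $r\le t$,*
$$|\mathcal R[U]|\lesssim t^{-4}D^2\mu\,\mathbf 1_{\{R\le r\le2t^2\}}+t^{-C}\ell\mu^{1/16}.\tag{4.8}$$

## 5. A quantitative stability estimate

We now show that the exact solution with the boundary values of $\Psi[U]$ follows the larger bubble, uniformly in $\varepsilon$.

**Theorem 5.1.** *Let $a$ be sufficiently small, and then $T$ sufficiently small. Let $\psi$ be a smooth solution of (3.2) on $\{r\le t,\ t_\varepsilon\le t<t_*\}$, where $t_*\le T$. Assume that $\psi=\Psi[U]$ on $r=t$, and that $(\psi,\psi_t)=(Q_\varepsilon,0)$ at $t=t_\varepsilon$. Then*
$$\sup_{r\le t}|\psi-Q_\ell|=o(1).\tag{5.1}$$
*Moreover, for $r_0\le\ell$, the energy in the disc of radius $r_0$ is at most $o(1)+Cr_0^2/\ell^2$.*

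**Remark 5.2.** Two terms in the relative energy identity cannot be handled by Gronwall's inequality. One is caused by the expansion of the bubble and is cancelled by the virial term in Step 5. The other comes from the oscillating acceleration $\ddot\lambda_A$. In Step 4 we spread it over many scales, which gains a factor $t^{1/2}$. What remains is small because $m$ is large while (4.3) holds.

*Proof.* We write $\|\cdot\|$ for the norm of $L^2((0,t),r\,dr)$, and set
$$\omega=\mu^{1/200},\quad \rho=\frac\ell\omega,\quad H=\log\frac\rho\ell=\frac1{200t},\quad \Theta=\ell\Big(\frac\mu\ell\Big)^{1/20},\quad \mathcal E=t^{-9/4}\Theta .$$
By (4.5), $\rho/\omega\le R$. Since $\ell\mu^{1/20}\le\Theta\le\ell$, negligible quantities are $o(t^N\mathcal E)$ for every $N$.

We have $\frac1{40}t^{-2}\le\dot{\mathcal E}/\mathcal E\le t^{-2}$. Over one period of $h''(t^{-3})$, which has length $O(t^4)$, the function $t^{-2}\mathcal E^2$ changes by a factor $1+o(1)$. Therefore (4.3) gives
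$$\int_0^t\tau^{-2}\mathcal E\,d\tau\le C_0\mathcal E(t),\qquad \int_0^t(1+|h''|)\tau^{-2}\mathcal E^2\,d\tau\le C_0\mathcal E(t)^2.\tag{5.2}$$

Where $0<\psi<2\pi$, write $\Lambda=r\cot(\psi/2)$. We correct the scale by the logarithmic average
$$\delta(t)=\int_0^1(\Lambda-U)(t,\ell e^{Hy})\,dy,$$
and define
$$\Psi=\Psi[U+\delta],\quad c=\cos\Psi,\quad s=\sin\Psi,\quad w=\frac{1-c}r,\quad g=\psi-\Psi,\quad W=w+\frac{sg}r .$$
Thus $W$ is the linearization of $(1-\cos\psi)/r$ at $\Psi$, and
$$\Big|W-\frac{1-\cos\psi}r\Big|\le\frac{g^2}{2r}.\tag{5.3}$$
The relative energy $e^2=\|X\|^2+\|Y\|^2$ is built from
$$X=\psi_t+WU_t,\qquad Y=\psi_r-\frac{\sin\psi}r+WU_r .$$

At $t=t_\varepsilon$ we have $\delta=0$, $g=0$ and $e=0$. We argue by continuity. On an interval starting at $t_\varepsilon$ we assume
$$0<\psi<2\pi\ \text{ on }[\ell,\rho],\qquad|\delta|\le t^{1/8}\ell,\qquad |g|\le t,\qquad e\le\mathcal E,\tag{5.4}$$
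and we improve each of these bounds. Under (5.4), $U+\delta=\ell(1+o(1))$ for $r\le R$. Lemma 4.5 then gives, for all $r\le t$,
$$\Big(w+\frac{|s|}r\Big)|\partial U|\lesssim t^{-C},\qquad |\partial U|+\frac{|U_r|}r\lesssim t^{-C}\mu^{1/8},\qquad\|w\|\lesssim t^{-1/2}.\tag{5.5}$$

*Step 1: Estimating $g$.* By the definition of $\delta$, the function $g$ vanishes at some point of $[\ell,\rho]$. In the variable $y=\log(r/\ell)$, call this point $y_0\in[0,H]$. By (3.3),
$$g_y=\kappa g+rY,\qquad \kappa=\frac{\sin\psi-s}{g}-sU_r=-\tanh y+o(1).$$
We integrate from $y_0$. To the right of $y_0$, the kernel is $O(e^{-|y-y'|/2})$. To the left, we use $-\kappa\le-\frac12+2\cdot\mathbf 1_{[-1,H]}$, which shows that the kernel is $O(e^{2H}e^{-|y-y'|/2})$. Young's inequality yields
$$\|g\|_\infty+\|g/r\|\lesssim\omega^{-2}e\lesssim t^{-C}\ell\mu^{-1/100}.\tag{5.6}$$
This improves the third bound in (5.4). It also improves the first, because $\pi/2-o(1)\le\Psi<\pi$ on $[\ell,\rho]$. Note that the right-hand side of (5.6) becomes negligible when multiplied by $\mu^{1/8}$ or by itself.

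*Step 2: Estimating $\delta$.* On $[\ell,\rho]$ we have $1-\cos\psi\ge\frac12$. By (3.3), applied to $\Lambda$, and by (5.3),
$$|\partial(\Lambda-U)|\le C_0r(|X|+|Y|)+C_0g^2|\partial U|.$$
The points $\ell e^{Hy}$ move with speed $O(t^{-2}\rho)=o(1)$. Hence, by the Cauchy–Schwarz inequality and up to negligible terms,
$$|\dot\delta|\le\frac{C_0}H\int_\ell^\rho(|X|+|Y|)\,dr\le\frac{C_0\,e}{\sqrt H}.$$
With (5.2) we obtain
$$|\dot\delta|\le C_0t^{1/2}\mathcal E,\qquad|\delta|\le C_0t^{5/2}\mathcal E\le C_0t^{1/4}\ell.\tag{5.7}$$
This improves the second bound in (5.4). It also gives $w|\dot\delta|\lesssim t^{-C}$.

*Step 3: The equations for $X$ and $Y$.* With $\eta=\psi_r-r^{-1}\sin\psi$, equation (3.2) yields
$$\psi_{tt}=\eta_r+\frac{1+\cos\psi}r\eta,\qquad \eta_t=\psi_{tr}-\frac{\cos\psi}r\psi_t .$$
Differentiating $W$, we find
$$W_t=\frac sr\psi_t+e_1,\qquad W_r=\frac sr\eta+\frac{\cos\psi}rW+e_2,$$
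where
$$e_1=-\frac{cg}r\,w(U_t+\dot\delta),\qquad e_2=\frac{s\sin\psi+csg-(1+\cos\psi)(1-c+sg)}{r^2}-\frac{cg}r\,wU_r .$$
Expand the numerator in $e_2$ using $\psi=\Psi+g$. The terms of order zero and one cancel, and the rest is $O((1-c)g^2+|s||g|^3)$. By (5.5) and (5.6), the norms $\|e_1\partial U\|$ and $\|e_2\partial U\|$ are therefore negligible.

Let $\bar c=\cos\Psi[U]$ and $\bar s=\sin\Psi[U]$. Substitution gives the exact identities
$$X_t-Y_r-\frac{1+\cos\psi}rY=WB+\frac sr(XU_t-YU_r)+e_1U_t-e_2U_r,$$
$$Y_t-X_r+\frac{\cos\psi}rX=\frac sr(XU_r-YU_t)+e_1U_r-e_2U_t,$$
with
$$B=\mathcal R[U]+2(\bar c-\cos\psi)\frac{U_r}r+\frac{\bar s-s}r(U_t^2-U_r^2).$$
By (4.8) and (5.5), $|B|\lesssim t^{-C}\mu^{1/8}$. Thus the terms
$$(W-w)B,\qquad w(c-\cos\psi)\frac{U_r}r,\qquad \frac srU_rX,\qquad \frac srU_rY$$
have negligible norm.

Two further terms have norm $o(t^{-2}\mathcal E)$. First, $D^3\mu\lesssim\Theta\log^3(1/t)$, so (4.8) gives
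$$\|w\mathcal R[U]\|\lesssim t^{-4}\Theta\log^3(1/t)+t^{-C}\ell\mu^{1/16}=o(t^{-2}\mathcal E).$$
Second, for $r\le R$, (3.3) shows that
$$|\bar s-s|\lesssim\frac{|\delta|\,r}{r^2+\ell^2},\qquad |\bar c-c|\le\frac{C_0|\delta|\,\ell}{r^2+\ell^2}.\tag{5.8}$$
For $r\ge R$, both differences are $O(|\delta|/R)$, and their contributions to $wB$ are negligible. Since $|\partial U|\lesssim t^{-2}\ell$ for $r\le R$, the last term of $B$ contributes $O(t^{-4}|\delta|)=o(t^{-2}\mathcal E)$ to $\|wB\|$.

Setting $V=sU_t/r$ and $G=2(\bar c-c)U_r/r$, we have shown that
$$X_t=Y_r+\frac{1+\cos\psi}rY+VX+wG,\qquad Y_t=X_r-\frac{\cos\psi}rX-VY\tag{5.9}$$
hold up to terms of norm $o(t^{-2}\mathcal E)$.

*Step 4: Spreading the term $wG$.* By (4.7) and (5.8), for $r\le R$,
$$|G|\le|\delta|\,\frac{\ell^2}{r^2+\ell^2}\log\Big(2+\frac r\ell\Big)\Big(\frac{C_0|h''|}{m}t^{-5}+Ct^{-4}\Big).\tag{5.10}$$
The part of $wG$ on $r\ge\rho$ therefore has norm $O(t^{-C}\omega^2|\delta|)$ plus a negligible quantity. This is $o(t^{-2}\mathcal E)$.

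Let $\bar G(t)$ be the mean of $G$ over $(0,\rho)$ with respect to $w^2r\,dr$. This measure has mass at least $H/C_0$. Its integral against $\ell^2(r^2+\ell^2)^{-1}\log(2+r/\ell)$ is at most $C_0$. Hence (5.7) and (5.10) give
$$\|w\bar G\,\mathbf 1_{r\le\rho}\|\le\Big(\frac{C_0|h''|}m+o(1)\Big)t^{-2}\mathcal E.\tag{5.11}$$

Define the Lipschitz function
$$b=\frac1{rw}\int_0^rw^2(G-\bar G)\,r'dr'\quad\text{for }r\le\rho,\qquad b=0\quad\text{for }r\ge\rho .$$
For $r\le\rho$ we have
$$|G|+|G_t|\lesssim t^{-C}\ell,\qquad |w_t|\lesssim t^{-C}w,\qquad \int_0^rw^2r'dr'\lesssim t^{-1}rw .$$
It follows that $|b|+|b_t|\lesssim t^{-C}\ell$. Since $b$ is supported in $r\le\rho$, the norms $\|b\|$ and $\|b_t\|$ are negligible.

From $w_r=(c-sU_r)w/r$ we obtain, for $r<\rho$,
$$b_r+\frac{1+\cos\psi}r\,b=w(G-\bar G)+\frac{\cos\psi-c+sU_r}{r}\,b .$$
The last term has negligible norm by (5.5) and (5.6). Thus $\tilde Y=Y+b$ satisfies
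$$X_t=\tilde Y_r+\frac{1+\cos\psi}r\tilde Y+VX+S_1,\qquad \tilde Y_t=X_r-\frac{\cos\psi}rX-V\tilde Y+S_2,\tag{5.12}$$
where $\|S_1\|+\|S_2\|$ is bounded by the right-hand side of (5.11).

*Step 5: The energy estimate.* Let
$$\beta=\dot\mu/\ell\in(0,t^{-2}],\qquad \chi_*=\chi\big(\log(r/\ell)/H\big).$$
Then $\chi_*=1$ for $r\le\rho$, $\chi_*=0$ for $r\ge\rho/\omega$, and $|r\partial_r\chi_*|\lesssim t$. Both $\beta r\chi_*$ and its time derivative are $o(1)$. Consider
$$I=\int_0^t\Big(\frac{X^2+\tilde Y^2}2+\beta r\chi_*X\tilde Y\Big)r\,dr=\Big(\frac12+o(1)\Big)\big(\|X\|^2+\|\tilde Y\|^2\big).$$
Apart from the terms containing $S_1$ and $S_2$, the system (5.12) gives
$$\partial_t\frac{X^2+\tilde Y^2}2=\frac{(rX\tilde Y)_r}r+V(X^2-\tilde Y^2),$$
$$\partial_t(X\tilde Y)=\frac{(X^2+\tilde Y^2)_r}2+\frac{(1+\cos\psi)\tilde Y^2-\cos\psi\,X^2}r .$$
Integrating by parts, we find
$$\begin{aligned}\dot I={}&\int_0^t\big(V-\beta\chi_*(1+\cos\psi)\big)(X^2-\tilde Y^2)\,r\,dr-\beta\int_0^t\chi_*\tilde Y^2\,r\,dr\\&+\frac t2(X+Y)^2\big|_{r=t}+\mathrm{Err},\end{aligned}$$
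where $|\mathrm{Err}|\le C_0\mathcal E(\|S_1\|+\|S_2\|)+o(t^{-2}\mathcal E^2)$.

The second integral has a good sign. In the first, the coefficient is $o(t^{-2})$. Indeed, for $r\le R$, (3.3) and (4.6) give
$$V=(1+c)\frac{U_t}{U+\delta}=(1+c)\big(\beta+o(t^{-2})\big).$$
Moreover, $\cos\psi=c+o(1)$, and $1+c=o(1)$ where $\chi_*\ne1$. For $r\ge R$ we have $V=o(1)$ and $\chi_*=0$.

On $r=t$, we differentiate the identity $\psi=\Psi[U]$ along the boundary and use (3.3). This gives
$$X+Y=\Big(W-\frac{1-\cos\psi}r\Big)(U_t+U_r),$$
which is negligible by (5.3) and (5.6). Altogether,
$$\dot I\le\Big(\frac{C_0|h''|}m+o(1)\Big)t^{-2}\mathcal E^2 .$$
Since $I(t_\varepsilon)=0$, (5.2) yields $e^2\le(C_0/m+o(1))\mathcal E^2$. We fix $a$ so that $C_0/m\le\frac14$ and then take $T$ small. This improves the last bound in (5.4). Hence (5.4) holds on all of $[t_\varepsilon,t_*)$.

Finally, (5.1) follows from (5.6), (5.7) and Lemma 4.5. The energy density is bounded by a constant times
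$$X^2+Y^2+\frac{g^2}{r^2}+W^2|\partial U|^2+\frac{s^2}{r^2}.$$
The first four terms have integral $o(1)$. The integral of the last over $r\le r_0\le\ell$ is $O(r_0^2/\ell^2)$. $\square$

## 6. Non-uniqueness and a posteriori error estimates

### 6.1. Proof of Theorem 3.1

Take $T$ so small that the closed disc of radius $9T$ lies in $\Omega$, and that the term $o(1)$ in the energy bound of Theorem 5.1 is below $E_*/2$.

*The two families.* For small $\varepsilon>0$, define the boundary values
$$\phi^B_\varepsilon(r)=\psi_\varepsilon(r,r)-Q_\varepsilon(r),\qquad \phi^A_\varepsilon(r)=\Psi[U](r,r)-Q_\varepsilon(r).$$
Both families are uniformly flat, by (4.4) and because $U=\varepsilon+\theta\Lambda_B$ on $r=t$. Both converge to $\psi_0(r,r)-\pi$ as $\varepsilon\to0$.

Apply Lemma 4.4 with $(\phi^+,\phi^-)=(\phi^A_\varepsilon,\phi^B_\varepsilon)$ and with $(\phi^+,\phi^-)=(\phi^B_\varepsilon,\phi^B_\varepsilon)$. For each of the two solutions $\hat\psi$, take the data
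$$\big(\pi+\chi(r/4T)(\hat\psi-\pi),\ \chi(r/4T)\hat\psi_t\big)\quad\text{at }t=0.$$
These data are smooth, since they differ from $(Q_\varepsilon,0)$ by flat functions near $r=0$. Let $\psi^A_\varepsilon$ and $\psi^B_\varepsilon$ be their evolutions. By finite speed of propagation, they agree with the respective $\hat\psi$ for $|t|\le r\le4T-|t|$. They equal $\pi$ for $r\ge9T$ and $|t|\le T$.

Two Lipschitz wave maps in a forward or backward cone coincide if they have the same lateral boundary values. This follows from the energy estimate for their difference, started at the vertex, because the boundary flux vanishes. For fixed $\varepsilon>0$, the map given by $\psi_\varepsilon$ is Lipschitz up to the vertex, by (4.1) and (4.4). Consequently,
$$\psi^B_\varepsilon(t,r)=\psi_\varepsilon(|t|,r)\ \text{ for }r\le|t|,\qquad \psi^A_\varepsilon(t,r)=\psi_\varepsilon(|t|,r)\ \text{ for }r\le-t,$$
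and $\psi^A_\varepsilon=Q_\varepsilon$ for $r\le t\le t_\varepsilon$. After time $t_\varepsilon$, Theorem 5.1 applies to $\psi^A_\varepsilon$. Since $\ell\ge\varepsilon$, its energy cannot concentrate. By (F3), both families are therefore smooth on $[-T,T]$.

*The limits.* Lemmas 4.3 and 4.4 give $C^\infty$ convergence of $\psi^B_\varepsilon$ away from the origin of space-time. In the region $r\ge2T$, we use instead continuous dependence for (3.2) away from the axis. The limit $\psi^B$ equals $\psi_0(|t|,r)$ for $r\le|t|$. In the same way, $\psi^A_\varepsilon\to\psi^B$ in $C^\infty$ outside the forward cone. This proves (a), with $d_*$ the data of $u^B$ at $t=-T$.

Along a sequence $\varepsilon_n\to0$, the maps given by $\psi^A_{\varepsilon_n}$ converge weakly in the energy space at every time. By (F2), the limit $u^A$ and the map $u^B$ are finite energy weak solutions with datum $d_*$.

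Passing to the limit in (5.1) gives $\sup_{r\le t}|\psi^A-Q_\mu|=o(1)$. Lemmas 4.1 and 4.3 give $\sup_{r\le t}|\psi^B-Q_{\lambda_B}|=o(1)$. At $r=t\mu$ we thus have $\psi^A=o(1)$ and $\psi^B=\pi+o(1)$. This proves (c). It also shows that, for $t\neq0$, both limits run from $0$ at the axis to $\pi$, so the degree is preserved.

*Energy conservation.* Let $E_0$ be the energy of $d_*$. Smooth convergence gives $E(u^B(t))=E_0$ for $t\ne0$.

Next, fix $t_1>0$. On $[t_1,T]$ we have $\ell\ge\mu(t_1)$. By Theorem 5.1, the energy of $\psi^A_{\varepsilon_n}$ in some fixed disc stays below $E_*$ for large $n$. By (F3) and finite speed of propagation, $v_n=\psi^A_{\varepsilon_n}/r$ is bounded in $L^3_tL^6_x$ near the axis of $\mathbb R^{1+4}$. These functions solve
$$v_{tt}-\Delta_{\mathbb R^4}v=\frac{2rv-\sin 2rv}{2r^3}=O(|v|^3).$$
Their limit solves the same equation with right-hand side locally in $L^1_tL^2_x$. Hence $\psi^A$ is an energy class solution on $[t_1,T]$, and its energy is constant on $(0,T]$.

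To identify this constant, recall that the energy in the disc of radius $t$ equals
$$\pi\int_0^t\Big(\psi_t^2+\Big(\psi_r-\frac{\sin\psi}r\Big)^2\Big)r\,dr+2\pi\big(1-\cos\psi(t,t)\big).$$
For $\psi^B$ this is $4\pi+o(1)$, by (3.3) and the bounds on $\partial\Lambda_B$. For $\psi^A$ it is at least $4\pi+o(1)$. The two solutions agree outside the disc, so $E(u^A(t))\ge E_0-o(1)$. Lower semicontinuity gives $E(u^A(t))\le E_0$. Therefore $E(u^A(t))=E_0$, and the convergence is strong. This proves (b). $\square$

### 6.2. Consequences for error control

Let $\mathcal D$ be the set of smooth data that equal the south pole at rest outside the compact set of Theorem 3.1, with the $C^\infty$ topology. For $d\in\mathcal D$, let $\mathcal S(d)$ be the set of finite energy weak solutions with datum $d$. Put
$$c_*=\tfrac12\|u^A(T)-u^B(T)\|_{L^2(\Omega)}>0 .$$

**Corollary 6.1.**

*(i) No selection $d\mapsto u_d\in\mathcal S(d)$ makes $d\mapsto u_d(T)$ continuous at $d_*$, even with values in the space of distributions.*

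*(ii) Let $\eta(v,d)\in[0,\infty]$ be defined for $d\in\mathcal D$ and for $v$ in any class of approximations having a final value $v(T)\in L^2(\Omega)$. Suppose that $\eta$ is upper semicontinuous in $d$, and reliable in the sense that*
$$\inf_{u\in\mathcal S(d)}\|u(T)-v(T)\|_{L^2(\Omega)}\le\eta(v,d).$$
*Then $\eta(v,d_*)\ge c_*$ for every $v$.*

*Proof.* Let $d_n^A$ and $d_n^B$ be the data of the two sequences. By (F1), $\mathcal S(d_n^A)=\{u_n^A\}$ and $\mathcal S(d_n^B)=\{u^B_n\}$. This gives (i).

For (ii), upper semicontinuity yields
$$\eta(v,d_*)\ge\limsup_n\eta(v,d_n^A)\ge\|u^A(T)-v(T)\|_{L^2(\Omega)},$$
and likewise for $u^B$. The triangle inequality completes the proof. $\square$

**Remark 6.2.** The reliability assumed in (ii) is minimal: the approximation need only be close to *some* weak solution. The corollary therefore covers every way of singling out one solution. The estimator of [5] is continuous in the data, which enter through the initial error in the energy norm. So its failure to converge after blow-up cannot be repaired in general by a better reconstruction or a better scheme. Convergence of a scheme *without* error control is not excluded.

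## Appendix

### Proof of Lemma 4.1

Fix a small $t_1$. Translate $t_1$ to $0$, and divide $t$, $r$, $\Lambda$ and $\lambda$ by $t_1^{12}$. This preserves the equation. We work on the triangle $|t|+r\le1$, and put
$$l=t_1^{-12}\lambda(t_1),\qquad \vartheta=t_1^{-4}\mu(t_1),\qquad L=1/t_1 .$$
In the new variables,
$$|\lambda-l|+|\lambda^{(j)}|\lesssim\vartheta\ \ (j\ge1),\qquad \vartheta/l\le L^{-4},\qquad \log(2+1/l)\lesssim L .$$
The function $v=\Lambda-\lambda$ has to satisfy $v=v_r=0$ at $r=0$ and
$$v_{rr}-v_{tt}+\frac prv_r=S,\qquad p=\frac{3\Lambda^2-r^2}{\Lambda^2+r^2},\qquad S=\ddot\lambda-\frac{2\Lambda\big((\dot\lambda+v_t)^2-v_r^2\big)}{\Lambda^2+r^2}.\tag{A.1}$$

*A linear estimate.* Suppose that $\Lambda\ge l/2$. Then $p\ge-1$, and $p\ge0$ for $r\le l/2$. Let $y$ solve $y_{rr}-y_{tt}+(p/r)y_r=F$ with $y=y_r=0$ at $r=0$. The functions $y_\pm=y_r\pm y_t$ satisfy
$$(\partial_r\mp\partial_t)y_\pm=F-\frac p{2r}(y_++y_-).$$
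Let $M(r)$ be the maximum of $|y_\pm|$ over the section of the triangle at radius $r$. Where it is attained, $y_++y_-$ is zero or has the sign of the maximizing function. Hence $M'\le\mathbf 1_{r>l/2}\,M/r+\sup|F|$, and so
$$|\partial y|\lesssim rL\sup|F|.\tag{A.2}$$

*A priori bounds.* As long as $|v|\le l/4$ and $|\partial v|\le\vartheta L^2$, we have $|S|\lesssim\vartheta$. Then (A.2) gives $|\partial v|\lesssim rL\vartheta$ and $|v|\lesssim L^{-3}l$, which improves both assumptions.

We claim that $|\partial\partial_t^jv|\lesssim rL^{C}\vartheta$ for every $j$, and argue by induction. The $i$-th derivatives of $p$ and of $\Lambda/(\Lambda^2+r^2)$ with respect to $\Lambda$ are $O(l^{-i})$ and $O(l^{-i-1})$, respectively. Thus $y=\partial_t^jv$ satisfies the linear equation with
$$|F|\le C(\vartheta L/l)\,|\partial y|+C_jL^{C_j}\vartheta,$$
where the first constant does not depend on $j$. In the terms $(\partial_t^ip)\,\partial_t^{j-i}v_r/r$ we have used the factor $r$ in the induction hypothesis. Since $\vartheta L^2/l\le L^{-2}$, the first term is absorbed in (A.2), and the claim follows. The equation then bounds $\partial_t^jv_{rr}$. Undoing the scaling gives (4.1).

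*Existence and smoothness.* Replace $p/r$ by $p/(r+\kappa)$, with $\kappa>0$. This is a regular semilinear Cauchy problem in the variable $r$, and all the bounds above hold uniformly in $\kappa$. Letting $\kappa\to0$ gives a solution. Applying (A.2) to a difference gives uniqueness, so the solutions on overlapping triangles agree.

Write the equation as $\Lambda_{rr}+3\Lambda_r/r=F$. Here $F$ is a smooth function of $r^2$, $\Lambda$, $\Lambda_t$, $\Lambda_{tt}$, $r\Lambda_r$ and $\Lambda_r^2$. The even extension of $\Lambda$ satisfies
$$\Lambda_r/r=\int_0^1y^3F(t,yr)\,dy .$$
If $\Lambda$ and its time derivatives are $C^j$ in $r$, with $j\ge1$, then $F$, $\Lambda_r/r$ and hence $\Lambda_{rr}$ are $C^{j-1}$. By induction, $\Lambda$ is smooth, with the stated bounds.

*The expansion.* We return to the original variables and let $\varrho=r^3/(r^2+\lambda^2)^2$. Then $r\varrho_r/\varrho$ is the function $p$ with $\Lambda$ replaced by $\lambda$. Using (4.1) and $\mu/\lambda\le t^{-4}$, we obtain
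$$(\varrho\Lambda_r)_r=\varrho\Big(\ddot\lambda-\frac{2\lambda\dot\lambda^2}{r^2+\lambda^2}+O(t^{-C}\mu r^2)\Big).$$
Now
$$\int_0^r\varrho\,dr'=r\varrho\,J(r/\lambda),\qquad \int_0^r\frac{\varrho\,dr'}{r'^2+\lambda^2}=\frac{r\varrho}{4\lambda^2},$$
and $r\varrho$ is increasing in $r$. Integration therefore gives (4.2). $\square$

### Proof of Lemma 4.3

The function $v=\psi-Q_\varepsilon$ satisfies
$$v_{rr}-v_{tt}=F[v]:=-\frac{v_r}r+\frac{\sin(2Q_\varepsilon+2v)-\sin2Q_\varepsilon}{2r^2}.\tag{A.3}$$
Away from the axis, $F$ is globally Lipschitz in $(v,v_r)$. So the solution of Lemma 4.1 continues, by evolution in $r$, to every triangle $|t-t_1|\le r_1-r$ with $r_1<t_1\le4T$. In this triangle $0<t<2t_1$.

On the curve $r=t^{12}$, Lemma 4.1 shows that $\partial_t^jv$ and $\partial_t^jv_r$ are $O(t^{-C}\mu)$. For every $N$ they are thus $O(r^N\mu(t_1)^{1/3})$, because $\mu(2t_1)^{2/3}=\mu(t_1)^{1/3}$.

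Let $M$ be the supremum of $r^{-N}(|v|/r+|\partial v|)$ over the part of the triangle with $r\ge t^{12}$. From any point there, we integrate towards smaller $r$ until we reach the curve: along characteristics for $v_r\pm v_t$, and at constant $t$ for $v$. This gives
$$M\le C_N\,\mu(t_1)^{1/3}+\frac CNM,$$
and the last term is absorbed for large $N$.

Each time derivative of $v$ satisfies a linear equation with the same bounds on its coefficients. Its source is a sum of products of lower derivatives divided by $r^2$, so the same argument applies inductively. Radial derivatives follow from (A.3) and $|\partial_r^jQ_\varepsilon|\lesssim r^{-j}$. The bounds are uniform as $r_1\nearrow t_1$, which proves (4.4) and smoothness up to $r=t$. Convergence as $\varepsilon\to0$ follows from compactness and from uniqueness in triangles. $\square$

### Proof of Lemma 4.4

In the coordinates $\xi=(r+t)/2$ and $\zeta=(r-t)/2$, the problem for (A.3) reads
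$$v(\xi,\zeta)=\phi^+(\xi)+\phi^-(\zeta)+\int_0^\xi\!\!\int_0^\zeta F[v],\qquad 0\le\xi,\zeta\le4T .$$
We use the norm $\sup r^{-N}(|v|/r+|v_\xi|+|v_\zeta|)$. Since $r=\xi+\zeta$ and $\int_0^\zeta(\xi+\zeta')^{N-1}d\zeta'\le r^N/N$, the right-hand side has Lipschitz constant $C/N$. It is a contraction for all large $N$. This gives existence and uniqueness.

The Picard iterates are uniformly flat, by induction on the order of differentiation. A mixed derivative of order $j+1$ is a derivative of $F$ of order $j-1$, and is therefore already controlled. For $\partial_\xi^{j+1}v$, the only new term under the integral in $\zeta$ is $\partial_\xi^{j+1}v/(2r)$ for the previous iterate. It again carries the factor $C/N$. The same holds for $\partial_\zeta^{j+1}v$. Continuous dependence follows from compactness and uniqueness. $\square$

### Proof of Lemma 4.5

The bounds on $U$ and its derivatives follow from Lemmas 4.1–4.3, from (4.5), and from the choice of $K$. In particular, (4.7) follows from (4.2) and the bound on $\ddot\lambda_A$. For $t\le2t_\varepsilon$, the cutoff $\theta$ does not affect (4.6), because $\mu\le\ell\mu^{3/4}$ there. It remains to prove (4.8).

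*The case $t\le2t_\varepsilon$.* The function $U-\varepsilon$, its derivatives up to order two, and $U_r/r$ are $O(t^{-C}\mu^{1/3})$. By (4.5), $\mu^{1/3}\le\varepsilon\mu^{1/12}$. Also $|\sin\Psi[U]|/r\lesssim1/\varepsilon$. Hence $\mathcal R[U]$ is negligible.

*The case $t\ge2t_\varepsilon$.* For $r\le R$ we have $U=\Lambda[\lambda_A]$, so $\mathcal R[U]=0$. For $r\ge R$, write $\mathcal R=\mathcal L-\mathcal N$ with
$$\mathcal L=\partial_t^2-\partial_r^2+\frac1r\partial_r,\qquad \mathcal N[U]=\frac{4U^2U_r/r+2U(U_t^2-U_r^2)}{r^2+U^2}.$$
The term $\mathcal N$ is cubic, and $U-\Lambda_B$ and its first derivatives are $O(t^{-C}\ell)$. So $\mathcal N[U]-\mathcal N[\Lambda_B]$ is negligible, and $\mathcal R[U]=\mathcal L(U-\Lambda_B)$ up to a negligible term. We have $\mathcal L\varepsilon=0$, and
$$|\mathcal L(\mu\chi(r/t^2))|+|\mathcal L(\nu\chi(r/t^4))|\lesssim t^{-4}D\mu\,\mathbf 1_{r\le2t^2}.$$

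Finally, we consider $\chi(r/R)Z$. For $R^2\le r\le2R$, (4.2) and Lemma 4.2 give
$$\frac{Z_r}r=f[\lambda_A]-f[\lambda_B]+(\ddot\mu+\ddot\nu)\Big(\log r-\frac12\Big)+O(\mu)=O(t^{-4}D^2\mu).$$
For $r\le R^2$, (4.1) gives $|Z_r|\lesssim t^{-C}\mu r$. Since $Z(t,0)=0$, we obtain on $[R,2R]$
$$\frac{|Z|}{R^2}+\frac{|Z_r|}R\lesssim t^{-4}D^2\mu,\qquad |Z_t|\lesssim\mu,$$
where the last bound again comes from (4.1). On the same interval, $\mathcal LZ=-\ddot\mu-\ddot\nu$ up to a negligible term. Hence $\mathcal L(\chi(r/R)Z)$ satisfies the bound (4.8) for $r\ge R$. $\square$
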